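\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathbb{U}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Approximating Transcendence Degree\\ in Small Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In zero or exponentially large characteristic, the transcendence degree $r$ of polynomials $f_1,\ldots,f_m\in\F[x_1,\ldots,x_n]$ is the rank of their Jacobian. Over other fields no efficient way of computing $r$ is known. We show that $r$ can be efficiently approximated over every finite field, with no assumption on inseparability. Let the $f_j$ have degree at most $\delta$ over $\F_q$.
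\begin{enumerate}
\item Given blackbox access, we find at least $(1-\varepsilon)r$ algebraically independent $f_j$'s in randomized $\poly(n,m,\delta^{1/\varepsilon},\log q)$ time. This is a polynomial time approximation scheme for arbitrary circuits of polynomial degree.
\item In characteristic $p$, the Jacobian is the first of a sequence of matrices whose ranks satisfy $\sum_e\rho_e=r$ and $\sum_e e\rho_e\le r\log_p\delta$.
\item We approximate the entropy of the map $(f_1,\ldots,f_m)$ within a factor $1\pm\varepsilon$, over fields of polynomial size and any characteristic.
\end{enumerate}
We do not obtain an exact polynomial time test for algebraic independence.
\end{abstract}

\section{Introduction}

A set of polynomials over a field $K$ is {\em algebraically independent} if it satisfies no nonzero polynomial relation over $K$. The size of a largest independent subset of $\{f_1,\ldots,f_m\}$ is its {\em transcendence degree}, or $\trdeg$. Beecken, Mittmann \& Saxena \cite{BMS} made this number a basic parameter of identity testing. It also measures the entropy of polynomial sources \cite{DGW,DGRV}.

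Suppose the $f_j$ have degree at most $\delta$ and $\trdeg$ $r$. If the characteristic is zero or exceeds $\delta^r$, then $r$ is the rank of the Jacobian matrix \cite{DGW,BMS}, and one random evaluation finds it. In smaller characteristic the Jacobian may vanish although $r=n$. Perron's degree bound still applies, but it leads to linear systems of exponential size, and annihilating polynomials are hard to compute \cite{Kay}. The lack of a substitute for the Jacobian is singled out as an obstacle in the conclusion of \cite{BMS}.

Several criteria have been found since. The Witt-Jacobian puts independence testing over finite fields in $\mathrm{NP}^{\#\mathrm P}$ \cite{MSS}, and counting points in fibers puts it in $\mathrm{AM}\cap\mathrm{coAM}$ \cite{GSS}. The work closest to ours is by Pandey, Saxena \& Sinhababu \cite{PSS}. They use Taylor expansions at a random point and get a randomized polynomial time test when the {\em inseparable degree} is constant. In general that degree can be as large as $\delta^r$. Approximation was studied by Bhargava, Bl\"aser, Jindal \& Pandey \cite{BBJP}. Their deterministic scheme is for constant $\delta$, and it relies on the Jacobian criterion.

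This leaves a basic question. Can an efficient algorithm estimate the $\trdeg$ of general circuits in characteristic $2$, even within a constant factor? We show that for circuits of polynomial degree it can, within every constant factor.

\subsection{Our main results}

Throughout, $f=(f_1,\ldots,f_m)$ is a tuple in $K[x_1,\ldots,x_n]$ of degree at most $\delta$, where $\delta\ge2$, and $r$ is its $\trdeg$. A {\em blackbox} for $f$ evaluates it at points over finite extensions of $K$. Circuits are division-free and have fanin two. Logarithms without a subscript are binary.

\begin{theorem}\label{thm:main}
Let $K=\F_q$ and let $T\ge2$ be an integer. There is a randomized blackbox algorithm, running in $\poly(n,m,\delta,T,\log q)$ time, that outputs a set $B\subseteq[m]$ such that with probability at least $2/3$ the polynomials $f_j$, $j\in B$, are algebraically independent and
\[
|B|\ \ge\ \Bigl(1-\frac{\log\delta}{\log T}\Bigr)\,r .
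\]
If $f$ is given by a circuit of size $s$ with $\mu$ multiplications, the time is $\poly(s,T,\log q)$ whatever the degree, and the guarantee also includes $|B|\ge r-\mu/\log T$.
\end{theorem}

The choice $T=\lceil\delta^{1/\varepsilon}\rceil$ gives a $(1-\varepsilon)$-approximation. No bound on $r$, on the characteristic or on the inseparable degree is assumed.

The algorithm rests on a structural fact. Inseparability can be exponentially deep, but only in a small fraction of the $r$ directions. In Sect.~\ref{sec:descent} we attach to $f$ a sequence of matrices $J_0,J_1,\ldots$, where $J_0$ is the usual Jacobian.

\begin{theorem}\label{thm:levels}
Let $K$ be perfect of characteristic $p$, and let $\rho_e=\rk J_e$. Then
\[
\sum_{e\ge0}\rho_e=r\qquad\text{and}\qquad\sum_{e\ge0}e\rho_e\le r\log_p\delta .
\]
In particular, the Jacobian has rank at least $(1-\log\delta/\log p)\,r$.
\end{theorem}

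Our last result concerns the Shannon entropy $\mathrm H(f)$ of $f(a)$ for a uniform $a\in\F_q^n$. Dvir, Gutfreund, Rothblum \& Vadhan \cite{DGRV} began the study of approximating it.

\begin{theorem}\label{thm:entropy}
Let $0<\varepsilon<1/2$, $K=\F_q$ and $q\ge(2\delta n/\varepsilon)^{2/\varepsilon}$. Then $\mathrm H(f)$ can be approximated within a factor $1\pm O(\varepsilon)$ in randomized blackbox $\poly(n,m,\delta^{1/\varepsilon},\log q)$ time.
\end{theorem}

\subsection{Organization and our approach}

Sect.~\ref{sec:prelim} collects the classical facts we need. In Sect.~\ref{sec:descent} we pick as many $f_j$ as the Jacobian certifies and treat them as constants. On their generic fiber all the other $f_j$ become exact $p$-th powers. We take roots and repeat. A direction that appears after $e$ rounds contributes a factor $p^e$ to an intersection multiplicity, which B\'ezout's theorem bounds by $\delta^r$. So all but $\varepsilon r$ directions have appeared once $p^{e+1}>\delta^{1/\varepsilon}$.

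It remains to run $\log_pT$ rounds in time polynomial in $T$. The functions at round $e$ are nested implicit functions. Writing out their Taylor expansions costs $n^{p^e}$, and even a loss of a factor $n$ per round is too much. We therefore only evaluate them on arcs. Sect.~\ref{sec:oracles} shows that each round then costs a factor $O(p^2)$, independent of $n$. Sect.~\ref{sec:algo} proves Theorems \ref{thm:main} and \ref{thm:entropy}. Two technical proofs are in the appendix.

The ingredients have classical relatives. Exponents like our levels $e$ occur in the structure theory of purely inseparable extensions \cite{Ras}. Frobenius twists of tangent spaces are used for algebraic matroids in \cite{BDP}. Expanding at a generic point is the method of \cite{PSS}. Newton iteration and divide-and-conquer solving over power series are standard \cite{BK,vdH}.

\section{Preliminaries: K\"ahler, Taylor \& B\'ezout}\label{sec:prelim}

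Let $K$ be a perfect field of characteristic $p$, and let $\U$ be an algebraic closure of $K(x)=K(x_1,\ldots,x_n)$. We regard $x\in\U^n$ as the {\em generic point}. For a tuple $y$ and an index set $S$, we write $y_S=(y_i)_{i\in S}$.

\subsection{Differentials and Taylor expansion}

A transcendence basis $y$ of $L/k$ is {\em separating} if $L/k(y)$ is separable.

\begin{lemma}[Differentials]\label{lem:diff}
Let $L$ be a finitely generated extension of a perfect field $k$ of characteristic $p$, with universal derivation $d:L\to\Omega_{L/k}$.
\begin{enumerate}
\item A tuple $y$ is a separating transcendence basis iff the $dy_i$ form a basis of $\Omega_{L/k}$.
\item We have $dh=0$ iff $h\in L^p$.
\item Every $h\in\bigcap_eL^{p^e}$ is algebraic over $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2) see \cite[Sect.~16.5]{Eis} and \cite[\S26]{Mat}. For (3), the algebraic closure of $k(h)$ in $L$ is finite over $k(h)$. If $h$ were transcendental, it would contain $h^{1/p^e}$, of degree $p^e$, for every $e$.
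\end{proof}

Let $k\subseteq L\subseteq\U$. An {\em expansion} of $L/k$ is a $k$-algebra homomorphism $\tau$ from $L$ to a power series ring over $\U$, such that $\tau(h)$ has constant term $h$ for all $h\in L$.

\begin{lemma}[Taylor expansion]\label{lem:taylor}
Let $L/k$ be as in Lemma \ref{lem:diff}, with $L\subseteq\U$.
\begin{enumerate}
\item Two expansions that agree on a separating transcendence basis are equal.
\item If $x_S$ is a separating transcendence basis, there is an expansion $\tau:L\to\U[[u_S]]$ with $\tau(x_i)=x_i+u_i$ for $i\in S$. The coefficient of $u_i$ in $\tau(h)$ is $\partial h/\partial x_i$, the coefficient of $dx_i$ in $dh$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y$ be a separating basis and write $L=k(y)(\theta)$. Series $\tau(y_i)$ with constant terms $y_i$ determine $\tau$ on $k(y)$, because nonzero polynomials in $y$ go to units. As $\theta$ is a simple root of its minimal polynomial, Hensel's lemma gives exactly one admissible $\tau(\theta)$. Finally, the coefficient of $u_i$ in $\tau(h)$ is a $k$-derivation in $h$ that agrees with $\partial/\partial x_i$ on $x_S$.
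\end{proof}

\subsection{Multiplicities}

For series $g_1,\ldots,g_d\in R=\U[[u_1,\ldots,u_d]]$ without constant terms, put
\[
\ell(g_1,\ldots,g_d):=\dim_\U R/\langle g_1,\ldots,g_d\rangle .
\]

\begin{lemma}[Multiplicities]\label{lem:mult}
Suppose $\ell(g_1,\ldots,g_d)$ is finite.
\begin{enumerate}
\item We have $\ell(g_1^p,\ldots,g_d^p)=p^d\,\ell(g_1,\ldots,g_d)$.
\item If the $g_i$ are polynomials, then $\ell(g_1,\ldots,g_d)\le\prod_i\deg g_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $R$ is free of rank $p^d$ over its subring $R^p$ of $p$-th powers. Frobenius shows that $R^p/\langle g_1^p,\ldots,g_d^p\rangle$ has dimension $\ell(g_1,\ldots,g_d)$. This gives (1). Part (2) is B\'ezout's bound for the multiplicity of an isolated zero. It holds even if the zero set has other components of positive dimension \cite[Sect.~12.3]{Ful}.
\end{proof}

\section{Frobenius descent: Repairing the Jacobian (proving Theorem \ref{thm:levels})}\label{sec:descent}

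\subsection{The levels}

Put $f_j^{(e)}:=f_j^{1/p^e}\in\U$. We define fields $K_e\subseteq\U$ and sets $S_e\subseteq[n]$, starting from $K_0=K$ and $S_0=[n]$. With $L_e:=K_e(x)$, they will satisfy:
\begin{quote}
$(*_e)$\quad $K_e$ is perfect, $x_{S_e}$ is a separating transcendence basis of $L_e/K_e$, and $f_j^{(e)}\in L_e$ for all $j$.
\end{quote}
Clearly $(*_0)$ holds. Given $(*_e)$, the {\em Jacobian of level $e$} is
\[
J_e:=\bigl(\partial f_j^{(e)}/\partial x_i\bigr)_{j\in[m],\,i\in S_e},\qquad\rho_e:=\rk J_e .
\]
A fixed Gaussian elimination procedure selects rows $B_e\subseteq[m]$ and columns $P_e\subseteq S_e$ of a nonsingular $\rho_e\times\rho_e$ submatrix. Let $K_{e+1}$ be the perfect closure of $K_e(f_{B_e})$ in $\U$, and let $S_{e+1}:=S_e\setminus P_e$.

\begin{lemma}[Descent]\label{lem:descent}
Assume $(*_e)$. Then $(f^{(e)}_{B_e},x_{S_{e+1}})$ is a separating transcendence basis of $L_e/K_e$, and $(*_{e+1})$ holds.
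\end{lemma}
\begin{proof}
The chosen submatrix is nonsingular, so the differentials of this tuple form a basis of $\Omega_{L_e/K_e}$. Lemma \ref{lem:diff}(1) gives the first claim.

The field $K_{e+1}$ is algebraic over $K_e(f^{(e)}_{B_e})$. Hence $x_{S_{e+1}}$ is algebraically independent over $K_{e+1}$. The compositum $L_{e+1}=K_{e+1}L_e$ is separable algebraic over $K_{e+1}(x_{S_{e+1}})$, by the first claim.

Every row of $J_e$ is a combination of the rows in $B_e$. So every $df_j^{(e)}$ is an $L_e$-combination of differentials of elements of $K_{e+1}\cap L_e$, and it maps to zero in $\Omega_{L_{e+1}/K_{e+1}}$. By Lemma \ref{lem:diff}(2), $f_j^{(e)}$ is a $p$-th power in $L_{e+1}$.
\end{proof}

\begin{lemma}[The levels find a basis]\label{lem:basis}
The sets $B_e$ are disjoint, and the $f_j$ with $j\in\bigcup_eB_e$ form a transcendence basis of $K(f)/K$. Thus $\sum_e\rho_e=r$.
\end{lemma}
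\begin{proof}
By Lemma \ref{lem:descent}, $f_{B_e}$ is algebraically independent over $K_e$, which contains all the polynomials chosen earlier. This proves disjointness and independence.

Consequently there is an $e_0$ with $\rho_e=0$ for all $e\ge e_0$. From then on $K_e$ and $L_e$ do not change, so $f_j\in\bigcap_eL_{e_0}^{p^e}$ for every $j$. By Lemma \ref{lem:diff}(3), $f_j$ is algebraic over $K_{e_0}$. That field is algebraic over the field generated over $K$ by the chosen polynomials.
\end{proof}

\subsection{The levels as power series}

Let $\tau_e:L_e\to\U[[u_{S_e}]]$ be the Taylor expansion of $L_e/K_e$, and put
\[
g_j^{(e)}:=\tau_e(f_j^{(e)})-f_j^{(e)} .
\]
The tuple $g^{(e)}$ has no constant terms, and its linear part is $J_e$. At the start, $g^{(0)}=f(x+u)-f(x)$.

By the formal implicit function theorem, the equations $g^{(e)}_{B_e}=0$ have a unique solution $u_{P_e}=\varphi_e(u_{S_{e+1}})$ without constant terms. Substituting it defines a surjection
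\[
\pi_e:\U[[u_{S_e}]]\to\U[[u_{S_{e+1}}]]\qquad\text{with kernel }\langle g^{(e)}_{B_e}\rangle .
\]

\begin{lemma}[Restrict, then take roots]\label{lem:step}
For all $j$ we have $\pi_e(g_j^{(e)})=(g_j^{(e+1)})^p$.
\end{lemma}
\begin{proof}
Both $\pi_e\circ\tau_e$ and $\tau_{e+1}|_{L_e}$ are expansions of $L_e/K_e$. Both send $x_i$ to $x_i+u_i$ for $i\in S_{e+1}$. Both fix $f_j^{(e)}$ for $j\in B_e$, the first by the choice of $\varphi_e$ and the second because $f_j^{(e)}\in K_{e+1}$. By Lemmas \ref{lem:descent} and \ref{lem:taylor}(1) they are equal. Now apply them to $f_j^{(e)}=(f_j^{(e+1)})^p$.
\end{proof}

\subsection{Deep levels are rare}

\begin{lemma}[Degree bound]\label{lem:budget}
We have $p^{\sum_ee\rho_e}\le\delta^r$. If a circuit with $\mu$ multiplications computes $f$, then also $p^{\sum_ee\rho_e}\le2^\mu$.
\end{lemma}
\begin{proof}
Write $B_{\ge e}=\bigcup_{e'\ge e}B_{e'}$, and define $P_{\ge e}$ likewise. These two sets have the same size. Set $u_i=0$ for all $i\notin P_{\ge0}$. Such an $i$ lies in every $S_e$, so this commutes with every $\pi_e$. Now $g^{(e)}_{B_{\ge e}}$ is a square system in the variables $u_{P_{\ge e}}$. Let $\ell_e$ be its multiplicity. For large $e$ the system is empty and $\ell_e=1$.

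Dividing by $g^{(e)}_{B_e}$ eliminates the variables $u_{P_e}$. By Lemma \ref{lem:step}, it turns the other equations into the $p$-th powers of $g^{(e+1)}_{B_{\ge e+1}}$. Downward induction with Lemma \ref{lem:mult}(1) shows that $\ell_e$ is finite and
\[
\ell_e=p^{|B_{\ge e+1}|}\,\ell_{e+1}.
\]
Hence $\ell_0=p^{\sum_ee\rho_e}$. The system at level $0$ consists of $r$ polynomials of degree at most $\delta$ in $r$ variables. Lemma \ref{lem:mult}(2) gives $\ell_0\le\delta^r$.

For the second bound, add a variable $w_v$ for each multiplication gate $v$. It stands for the value of $v$ at $x+u$ minus its value at $x$. Every gate is then an affine function of $(u,w)$. Each $w_v$ is defined by an equation of degree at most $2$ that expresses it through $u$ and earlier $w$'s. Adding these variables and equations does not change the local algebra. The enlarged system has $\mu$ equations of degree at most $2$ and $r$ linear ones, so $\ell_0\le2^\mu$.
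\end{proof}

Lemmas \ref{lem:basis} and \ref{lem:budget} prove Theorem \ref{thm:levels}. Its last assertion follows from $r-\rho_0\le\sum_ee\rho_e$.

\begin{remark}
The bound is attained by a variant of the example that \cite{BMS} give for Perron's bound. Let $\delta=p^a$, $f_i=x_{i+1}-x_i^\delta$ for $i<n$, and $f_n=x_n^\delta$. Then $\rho_0=n-1$ and $\pi_0(g_n^{(0)})=u_1^{\delta^n}$. So the last direction appears at level $an=r\log_p\delta$.
\end{remark}

\section{Arc oracles: Passing to the next level}\label{sec:oracles}

In this section $F$ is any perfect field of characteristic $p$. A {\em step} is a field operation, a $p$-th root or a zero test in $F$. An {\em arc} is a tuple of polynomials in $tF[t]$. We consider tuples $g$ of at most $m$ power series over $F$, in at most $n$ variables and without constant terms.

\begin{defn}
An {\em arc oracle of cost $C$} for $g$ is a procedure that takes a power of two $N$, the {\em precision}, and an arc $z$ of degree less than $N$. It returns $g(z)\bmod t^N$ within $CN^2$ steps. We always assume $C\ge(n+m)^3$.
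\end{defn}

Calls of precision $2$ reveal the linear part of $g$. The next two lemmas implement the two halves of Lemma \ref{lem:step}. Their implied constants are absolute, which is what our application needs.

\begin{lemma}[Implicit functions]\label{lem:implicit}
Let $g(y,z)$ have an arc oracle of cost $C$. Suppose that $M=\frac{\partial g_B}{\partial y}(0)$ is square and invertible, and that $M^{-1}$ is given. Let $y=\varphi(z)$ be the solution of $g_B=0$ without constant terms. Then $g(\varphi(z),z)$ has an arc oracle of cost $O(C)$. At precision $N$ it makes only calls of precision at most $N$.
\end{lemma}
\begin{proof}[Proof sketch]
We run Newton's iteration without ever computing the Jacobian along the arc, which would take up to $n$ calls. A product of the Jacobian with one vector is a finite difference and takes two calls. The linear systems are solved by divide and conquer. This makes many calls, but most have low precision, and the quadratic costs sum geometrically. The full proof is in Appendix \ref{app:implicit}.
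\end{proof}

\begin{lemma}[Roots]\label{lem:root}
If $(g_j^p)_j$ has an arc oracle of cost $C$, then $g$ has one of cost $O(p^2C)$. At precision $N$ it makes one call, of precision less than $2pN$.
\end{lemma}
\begin{proof}
Given $z$, call the oracle on the same arc, with the power of two in $[pN,2pN)$ as precision. If $g_j(z)=\sum_ic_it^i$, then $g_j(z)^p=\sum_ic_i^pt^{pi}$. Return the $p$-th roots of the coefficients of $t^{pi}$ for $i<N$.
\end{proof}

\section{Approximation schemes}\label{sec:algo}

\subsection{Transcendence degree (proving Theorem \ref{thm:main})}

Let $E:=\lfloor\log_pT\rfloor$. Algebraic extensions of $K$ preserve $\trdeg$, so we may assume $|K|>2\delta T^2$. The following program $\Pi$ takes a point $a\in F^n$, for any perfect field $F\supseteq K$.
\begin{enumerate}
\item Let $\mathcal O_0$ be an arc oracle for $f(a+u)-f(a)$.
\item For $e=0,\ldots,E$, read off the linear part from $\mathcal O_e$. By Gaussian elimination find $B_e$, $P_e$ and the inverse of the selected submatrix. If $e<E$, define $\mathcal O_{e+1}$ from $\mathcal O_e$ by Lemma \ref{lem:implicit} followed by Lemma \ref{lem:root}.
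\item Output $B=B_0\cup\cdots\cup B_E$.
\end{enumerate}
At a special point $a$, the series handed to Lemma \ref{lem:root} need not be $p$-th powers. The procedures can be run regardless, within the same number of steps.

\paragraph{Number of steps}
The oracle $\mathcal O_0$ is only needed up to precision $2(2p)^E\le2T^2$. Given a circuit, we evaluate it over $F[t]/\langle t^N\rangle$, so the cost is $C_0=\poly(s)$. Given a blackbox, we interpolate $f(a+z(t))$ from $\delta N+1$ values of $t$ in $K$. Counting a query as a step, the cost is $C_0=\poly(n,m,\delta)$.

Lemmas \ref{lem:implicit} and \ref{lem:root} give $C_{e+1}\le cp^2C_e$ for an absolute constant $c\ge1$. Since $2^E\le p^E\le T$,
\[
C_E\le(cp^2)^EC_0\le T^{2+\log c}\,C_0 .
\]
Thus $\Pi$ takes at most $\sigma=\poly(C_0,T)$ steps.

\paragraph{The generic run}
Take $F=\U$ and $a=x$. By Lemma \ref{lem:step} and induction, $\mathcal O_e$ is an arc oracle for $g^{(e)}$, and the sets $B_e$ are those of Sect.~\ref{sec:descent}. By Lemma \ref{lem:basis}, $f_B$ is algebraically independent. As $p^{E+1}>T$, Lemma \ref{lem:budget} gives
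\[
r-|B|=\sum_{e>E}\rho_e\le\frac{\sum_ee\rho_e}{E+1}\le\frac{r\log\delta}{\log T}.
\]
For a circuit, the same lemma lets us replace $r\log\delta$ by $\mu$.

\paragraph{A random run}
It remains to replace the generic point by a random one.

\begin{lemma}[Specialization]\label{lem:special}
There is an explicit $D$ such that, for every finite field $F\supseteq K$ and uniform $a\in F^n$,
\[
\Pr[\Pi(a)\ne\Pi(x)]\le D/|F| .
\]
Here $\log D=\poly(\sigma,\log p)$.
\end{lemma}
\begin{proof}[Proof sketch]
Every value in the generic run is a rational function of exponential degree in the $x_i^{1/p^\sigma}$. If no nonzero numerator or denominator vanishes, all zero tests have the same outcomes. The full proof is in Appendix \ref{app:special}.
\end{proof}

We construct the smallest extension $F$ of $K$ with $|F|\ge10D$, by sampling an irreducible polynomial, with failure probability at most $1/10$. Then we run $\Pi$ at a random point of $F^n$. A $p$-th root is a power with exponent $|F|/p$, so every step takes $\poly(\log|F|)$ time. This proves Theorem \ref{thm:main}.\qed

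\subsection{Entropy (proving Theorem \ref{thm:entropy})}

In large characteristic, entropy was related to $\trdeg$ in \cite{DGW} by way of the Jacobian. For our purpose the polynomial method suffices, and it works in every characteristic.

\begin{lemma}[Entropy and trdeg]\label{lem:entropy}
Under the assumptions of Theorem \ref{thm:entropy},
\[
(1-\varepsilon)\,r\log q\le\mathrm H(f)\le(1+\varepsilon)\,r\log q .
\]
\end{lemma}
\begin{proof}
We may assume $r\ge1$. The closure $V$ of the image of $f$ over $\overline K$ has dimension $r$. A generic affine subspace of codimension $r$ meets $V$ in $\deg V$ points, all in the image. Its preimage therefore has at least $\deg V$ components, and is cut out by $r$ polynomials of degree at most $\delta$. B\'ezout's inequality gives $\deg V\le\delta^r$. An affine variety of dimension $r$ has at most $q^r\deg V$ points over $\F_q$ \cite[Lemma 2.1]{CM}. Hence $\mathrm H(f)\le r\log(\delta q)$, which gives the upper bound.

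For the lower bound, let $f_1,\ldots,f_r$ be independent. Put $\eta=\varepsilon/2$ and $d=\lceil\eta q/\delta\rceil-1$. If $A$ is a nonzero $r$-variate polynomial of degree at most $d$, then $A(f_1,\ldots,f_r)$ is nonzero of degree less than $\eta q$. By the Schwartz-Zippel lemma it cannot vanish on a set $W\subseteq\F_q^n$ of density at least $\eta$. Every such $W$ therefore satisfies
\[
|f(W)|\ge\binom{d+r}{r}\ge\Bigl(\frac{\eta q}{\delta r}\Bigr)^r=:\Lambda .
\]
Fewer than $\Lambda$ values of $f$ have probability greater than $1/\Lambda$, so these values have total probability less than $\eta$. Since $\delta r/\eta\le q^{\varepsilon/2}$, we get
\[
\mathrm H(f)\ge(1-\eta)\log\Lambda\ge(1-\varepsilon/2)^2\,r\log q .\qedhere
\]
\end{proof}

To prove Theorem \ref{thm:entropy}, apply Theorem \ref{thm:main} with $T=\lceil\delta^{1/\varepsilon}\rceil$ and output $|B|\log q$.\qed

\section{Conclusion}

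Over every finite field, the $\trdeg$ of polynomial-degree circuits has a randomized polynomial time approximation scheme. Most directions appear within logarithmically many levels of Frobenius descent, and each level costs only a factor $O(p^2)$.

The exact problem stays open. As the remark after Lemma \ref{lem:budget} shows, one direction can sit at level $r\log_p\delta$, which our algorithm needs exponential time to reach. Can access to the circuit be used to skip a long run of levels with $\rho_e=0$?

Our algorithm is also randomized. For sparse inputs of constant $\trdeg$, a polynomial-size hitting set for the minors of the $J_e$ would be a natural route to the efficient faithful homomorphisms over arbitrary fields asked for in \cite{BMS}.

\appendix

\section{Proofs for Sect.~\ref{sec:oracles}: Arc oracles}\label{app:implicit}

\begin{proof}[Proof of Lemma \ref{lem:implicit}]
If $B$ is empty there is nothing to do. Otherwise put $G:=M^{-1}g_B$. It has an arc oracle of cost $O(C)$, and $\frac{\partial G}{\partial y}(0)=I$. Below, $L$ is a power of two with $2L\le N$. Arguments of oracle calls are truncated to the precision of the call.

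{\em Multiplying by the Jacobian.} Fix arcs $y,z$ and let $H:=\frac{\partial G}{\partial y}(y,z)$. This is a matrix over $F[[t]]$ with $H\equiv I\pmod t$. For every vector $w$ over $F[t]$,
\begin{equation}\label{eqn:diff}
G(y+t^Lw,z)-G(y,z)\equiv t^LHw\pmod{t^{2L}} .
\end{equation}
So two calls of precision $2L$ give $Hw\bmod t^L$, in $O(CL^2)$ steps.

{\em Solving $Hw\equiv b\pmod{t^L}$.} If $L=1$, take $w=b$. Otherwise, recursively find $w_0$ with $Hw_0\equiv b\pmod{t^{L/2}}$. Compute
\[
b':=(b-Hw_0)/t^{L/2}\bmod t^{L/2}
\]
by one multiplication as above. Recursively find $w_1$ with $Hw_1\equiv b'\pmod{t^{L/2}}$, and return $w_0+t^{L/2}w_1$. The number of steps satisfies $S(L)\le2S(L/2)+O(CL^2)$. Hence $S(L)=O(CL^2)$.

{\em Newton's iteration.} Let $z$ be the input arc. We construct arcs $y_L$ with $G(y_L,z)\equiv0\pmod{t^L}$, starting from $y_1=0$. Given $y_L$, one call of precision $2L$ yields
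\[
b:=-G(y_L,z)/t^L\bmod t^L .
\]
Solve $Hw\equiv b\pmod{t^L}$, with $H$ taken at $(y_L,z)$. By \eqref{eqn:diff}, the arc $y_{2L}:=y_L+t^Lw$ has the required property. Summing over $L=1,2,4,\ldots,N/2$, we reach $y_N$ in $O(CN^2)$ steps.

Since $G(\varphi(z),z)=0$, we can write $G(y_N,z)=H'\cdot(y_N-\varphi(z))$ for a matrix $H'\equiv I\pmod t$. Therefore $y_N\equiv\varphi(z)\pmod{t^N}$. One more call, on $(y_N,z)$, returns $g(\varphi(z),z)\bmod t^N$.
\end{proof}

\section{Proofs for Sect.~\ref{sec:algo}: Approximation schemes}\label{app:special}

\begin{proof}[Proof of Lemma \ref{lem:special}]
Put $\xi_i:=x_i^{1/p^\sigma}$. Let $\Delta:=n\delta$ for a blackbox, and $\Delta:=2$ for a circuit. We represent each value in the run $\Pi(x)$ as a fraction of polynomials in $K[\xi]$, without cancelling. We claim that after $i$ steps all numerators and denominators are polynomials in the $\xi_l^{p^{\sigma-i}}$, of degree at most $p^\sigma\Delta^i$ in $\xi$.

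This holds for the inputs $x_l=\xi_l^{p^\sigma}$ and for constants from $K$. A field operation at most doubles the largest degree. A query at $(A_1/A'_1,\ldots,A_n/A'_n)$ has answers with denominator $\prod_l(A'_l)^\delta$, so it multiplies the largest degree by at most $n\delta$. Before any step, all the polynomials lie in $K[\xi_1^p,\ldots,\xi_n^p]$. As $K$ is perfect, a $p$-th root can be taken in the numerator and the denominator separately. This proves the claim.

The run produces at most $n+\sigma m$ values. Let $Q\in K[\xi]$ be the product of all their denominators and all their nonzero numerators. Then $Q\ne0$ and
\[
\deg Q\le D:=2(n+\sigma m)(p\Delta)^\sigma .
\]
We may take the step bound $\sigma$ to be at least $n$, $m$ and $\Delta$, so $\log D=\poly(\sigma,\log p)$.

Let $\alpha\in F^n$ satisfy $Q(\alpha)\ne0$, and put $a_l=\alpha_l^{p^\sigma}$. The substitution $\xi\mapsto\alpha$ is defined on all values of the generic run and keeps the nonzero ones nonzero. It commutes with field operations and queries. It also commutes with $p$-th roots, since these are unique. By induction on the steps, $\Pi(a)$ follows the same path as $\Pi(x)$ and outputs the same set.

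The map $\alpha\mapsto a$ permutes $F^n$. By the Schwartz-Zippel lemma, $Q(\alpha)=0$ has probability at most $D/|F|$.
\end{proof}

\end{document}
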